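\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Ps}{\mathsf{P}_{\star}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Best}{\mathsf{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Sens}{Sens}
\DeclareMathOperator{\Div}{Div}

\title{The Degree Needed to Optimize the Sherrington--Kirkpatrick Model}
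\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how large the degree of a polynomial algorithm must be for it to find a near ground state of the Sherrington--Kirkpatrick spin glass. We prove that, in the high-dimensional limit, the best polynomial of degree $D$ misses the ground state energy by $\Theta(1/\log^2D)$. Accuracy $\varepsilon$ therefore takes degree $\exp(\Theta(\varepsilon^{-1/2}))$, although the model has no overlap gap. The lower bound extends to Lipschitz algorithms, and it shows that every $\varepsilon$-optimal algorithm reacts to perturbations of the couplings at noise level $\exp(-c\varepsilon^{-1/2})$. Its proof reveals the couplings in a random order and uses the fact that the output does not depend on this order. The matching upper bound comes from a message passing algorithm whose sensitivity after $p$ steps is only $\exp(O(\sqrt p))$.
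\end{abstract}

\tableofcontents

\section{Introduction}

We study the maximization over $x\in\{-1,1\}^N$ of the \emph{Sherrington--Kirkpatrick (SK) Hamiltonian} \cite{SK}
\begin{equation}\label{eq:model}
H(x)=\tfrac12\ip{x}{Ax},\qquad A=\frac{G+G^{\top}}{\sqrt{2N}},
\end{equation}
where $G\in\R^{N\times N}$ has i.i.d.\ standard Gaussian entries. The maximum of $H/N$ converges to the Parisi constant $\Ps\approx0.763$ \cite{Parisi,Talagrand,AC17}. The problem is a standard test case for algorithms in random non-convex optimization.

\paragraph*{Algorithms} The value $\Ps$ is known to be algorithmically accessible.
\begin{itemize}
\item \emph{Message passing.} Following work of Subag on spherical models \cite{Subag}, Montanari \cite{Montanari} and El Alaoui, Montanari and Sellke \cite{EMS} designed incremental approximate message passing (AMP) algorithms. These reach $\Ps-\varepsilon$ with $C(\varepsilon)$ matrix-vector products, provided the model has no overlap gap. That hypothesis was proved in 2026 \cite{Lopatto,Chen,OpenAI}.
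\item \emph{Polynomials.} A bounded number of AMP steps can be simulated by polynomials of bounded degree \cite{GJW,IS}. Hence some degree $D(\varepsilon)$, independent of $N$, suffices for accuracy $\varepsilon$. These simulations compose one polynomial per step, so their degree is at least exponential in the number of steps.
\end{itemize}

\paragraph*{Lower Bounds} Low-degree polynomials and Lipschitz maps are the main classes for which hardness of random optimization can be proved.
\begin{itemize}
\item \emph{Overlap gaps.} Gamarnik, Jagannath and Wein \cite{GJW} showed that low-degree polynomials fail to optimize pure even spin glasses of order at least four. Huang and Sellke \cite{HS21} found the exact threshold for $O(1)$-Lipschitz algorithms in even mixed models, and Sellke \cite{Sellke} found the low-degree threshold for pure spherical models. In the SK model the threshold is $\Ps$ itself, so these theorems exclude no energy below $\Ps$.
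\item \emph{Other obstructions.} Polynomials of degree $o(N)$ cannot find strictly stable local optima of the SK model \cite{HS25}. This does not limit the energy they reach.
\end{itemize}
The growth of $D(\varepsilon)$ has thus remained undetermined. One might expect it to be polynomial in $1/\varepsilon$, as it is when the cube is replaced by the sphere. There, Chebyshev polynomials of degree $D$ in $A$ come within $O(D^{-2})$ of the optimum. We know of no earlier superpolynomial lower bound on $D(\varepsilon)$.

\paragraph*{Our Contributions} We determine $\log D(\varepsilon)$ up to a constant factor.
\begin{itemize}
\item The best degree-$D$ polynomial has energy $\Ps-\Theta(1/\log^2D)$ (Theorem~\ref{thm:main}). No symmetry or overlap concentration is assumed of the polynomial.
\item The same obstruction applies to every algorithm of bounded influence, and in particular to Lipschitz algorithms. We also identify $\exp(-\Theta(\varepsilon^{-1/2}))$ as the largest noise level that an $\varepsilon$-optimal algorithm can tolerate (Theorem~\ref{thm:stable}).
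\item We construct an AMP algorithm that attains this level of stability (Proposition~\ref{prop:amp}).
\end{itemize}

\paragraph*{Related Recent Work} Herman, Chakrabarti, Kim and Ozgul \cite{HCKO} give an approximation algorithm for the SK model whose running time is polynomial in $N$ and $1/\varepsilon$. Our results show that neither the degree nor the Lipschitz constant of any such algorithm can be polynomial in $1/\varepsilon$. The only recent result on which our proofs depend is the structure theorem for the Parisi minimizer in \cite{Chen}, stated in Fact~\ref{fact:parisi}.

\paragraph*{Organization} Section~\ref{sec:prelim} collects definitions and known results. Section~\ref{sec:main} states the theorems. Section~\ref{sec:ideas} explains the argument and deduces the theorems from intermediate results, which are proved in the appendices.

\paragraph*{Notation} We write $\ip{x}{y}_N=\ip{x}{y}/N$ and $\|x\|_N^2=\ip xx_N$. The norm $\|\cdot\|$ is the Euclidean or Frobenius norm for arrays and the $L^2$ norm for random variables. The map $\clip$ projects onto $[-1,1]^N$. Scalar functions act entrywise on vectors, and $[n]=\{1,\dots,n\}$. The letters $c,C$ denote positive absolute constants that may change from line to line.

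\section{Preliminaries}\label{sec:prelim}

\subsection{Algorithms, Degree and Stability}

\begin{definition}
An \emph{algorithm} is a measurable map $m=m(G,\omega)\in[-1,1]^N$, where the seed $\omega$ is independent of $G$. Its \emph{energy} is $\En(m)=\E H(m)/N$. The best energy at degree $D$ is
\[
\Best_N(D)=\sup\big\{\En(\clip\circ F):\ F:\R^{N\times N}\to\R^N\text{ is a polynomial},\ \deg F\le D,\ \E\|F(G)\|_N^2\le1\big\}.
\]
\end{definition}

Rounding the coordinates of $m$ independently to $\pm1$, with the same means, changes the energy by $O(N^{-1/2})$. Nothing is lost by working in the solid cube.

For $\eta\in[0,1]$ let $\rho=1-\eta$ and $G'=\rho G+\sqrt{1-\rho^2}\,\widetilde G$, where $\widetilde G$ is an independent copy of $G$. Let $m^{[d]}$ be the degree-$d$ part of the Hermite expansion of $m(\cdot,\omega)$. The \emph{sensitivity} and \emph{influence} of $m$ are
\begin{align*}
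\Sens_\eta(m)^2&=\E\|m(G,\omega)-m(G',\omega)\|_N^2=2\sum_{d}(1-\rho^d)\,\E\|m^{[d]}\|_N^2,\\
\Inf(m)&=\tfrac1N\E\|\nabla_Gm\|^2=\sum_d d\,\E\|m^{[d]}\|_N^2 .
\end{align*}
Thus $\Sens_\eta$ is nondecreasing in $\eta$, and $\Sens_\eta(m)^2\le2\eta\Inf(m)$.

\begin{lemma}\label{lem:trunc}
For all large $N$, every algorithm $m$ and every integer $D\ge2$,
\[
\En(m)\le\Best_N(D)+3\Sens_{1/D}(m).
\]
\end{lemma}

\begin{proof}
Let $F=\sum_{d\le D}m^{[d]}$. For each seed, $F$ is admissible in the definition of $\Best_N(D)$. Since $2(1-(1-1/D)^d)\ge1$ for $d>D$,
\[
\E\|m-\clip F\|_N^2\le\E\|m-F\|_N^2\le\Sens_{1/D}(m)^2 .
\]
On the cube, $|H(x)-H(y)|/N\le\|A\|_{\rm op}\|x-y\|_N$. Also $\E\|A\|_{\rm op}^2\le9$ for large $N$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The Parisi Diffusion}

For a nonnegative, nondecreasing, integrable function $\gamma$ on $[0,1)$, let $\Phi$ solve
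\[
\partial_t\Phi+\tfrac12\big(\partial_x^2\Phi+\gamma(t)(\partial_x\Phi)^2\big)=0,\qquad\Phi(1,x)=|x|.
\]
The Parisi formula \cite{AC17} says that $\Ps$ is the minimum over $\gamma$ of $\Phi(0,0)-\frac12\int_0^1t\gamma(t)\dd t$. From now on $\gamma$ is the minimizer and $u=\partial_x\Phi$. Given a Brownian motion $B$, define
\begin{equation}\label{eq:sde}
\mathrm dX_t=\gamma(t)u(t,X_t)\dd t+\mathrm dB_t,\quad X_0=0,\qquad M_t=u(t,X_t),\qquad\chi(t)=\E\,u_x(t,X_t).
\end{equation}

\begin{fact}[{\cite[Theorem 1.3 and Section 3.1]{Chen}, building on \cite{AC17,CHL,Lopatto}}]\label{fact:parisi}
\leavevmode
\begin{enumerate}
\item The function $\gamma$ is smooth and strictly increasing on $[0,1)$, and $\gamma(0)=0$.
\item The function $\Phi$ is continuous on $[0,1]\times\R$, and is even, convex and $1$-Lipschitz in $x$. For $T<1$, its $x$-derivatives of each positive order are bounded and continuous on $[0,T]\times\R$.
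\item $\E M_t^2=t$ for every $t\in[0,1)$.
\end{enumerate}
\end{fact}

It\^o's formula gives $\mathrm dM_t=u_x\dd B_t$ and $\mathrm d\,u_x(t,X_t)=-\gamma u_x^2\dd t+u_{xx}\dd B_t$. Together with Fact~\ref{fact:parisi}, this yields for $t<1$
\begin{equation}\label{eq:ident}
\E\,u_x(t,X_t)^2=1,\qquad\chi'(t)=-\gamma(t),\qquad\E[M_t(B_s-B_r)]=\int_r^s\chi\quad(r\le s\le t).
\end{equation}
The bounded martingale $M$ converges to a limit $M_1\in\{-1,1\}$, and the last identity extends to $t=1$.

The next lemma says that a nearly optimal solution of the underlying control problem must be close to $M$. It is a quantitative form of the control representation of $\Phi$ \cite{AC15} and of the duality argument of \cite{EMS}. Both lemmas below are proved in Appendix~\ref{app:parisi}.

\begin{lemma}\label{lem:stab}
We have $\Ps=\int_0^1\chi$. Moreover, let $B$ be a Brownian motion for a filtration $(\cF_t)_{t\le1}$, let $\sigma\in[-1,1]$ be $\cF_1$-measurable, and put $V_t=\E[\sigma\mid\cF_t]$. If $\mu\ge0$ and $\E V_t^2\ge t-\mu$ for all $t$, then
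\[
\E(V_{1/2}-M_{1/2})^2\le C\big(\Ps-\E[\sigma B_1]+C\mu\big).
\]
\end{lemma}

\begin{lemma}\label{lem:growth}
Let $\ell(t)=(1-t)^{-8/15}$. For all $t<1$,
\[
\gamma(t)\le C\ell(t),\quad\|u_x(t,\cdot)\|_\infty\le C\ell(t),\quad\|u_{xx}(t,\cdot)\|_\infty\le C\ell(t)^2,\quad\chi(t)\le C(1-t)^{7/15}.
\]
\end{lemma}

\section{Main Results}\label{sec:main}

\subsection{The Optimal Energy at Degree $D$}

\begin{theorem}\label{thm:main}
There are constants $0<c<C<\infty$ such that, for every integer $D\ge2$,
\[
\Ps-\frac{C}{\log^2D}\ \le\ \liminf_{N\to\infty}\Best_N(D)\ \le\ \limsup_{N\to\infty}\Best_N(D)\ \le\ \Ps-\frac{c}{\log^2D}.
\]
\end{theorem}

Equivalently, the least degree that reaches energy $\Ps-\varepsilon$ is $\exp(\Theta(\varepsilon^{-1/2}))$ as $\varepsilon\to0$.

\subsection{Stable Algorithms}

\begin{theorem}\label{thm:stable}
There are constants $c,C,\varepsilon_0>0$ with the following properties.
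\begin{enumerate}
\item If $D\ge2$ is an integer and $\Inf(m_N)\le D$ for all $N$, then $\limsup_N\En(m_N)\le\Ps-c/\log^2D$.
\item Let $0<\varepsilon\le\varepsilon_0$. Every sequence of algorithms with $\liminf_N\En(m_N)\ge\Ps-\varepsilon$ satisfies
\[
\liminf_{N}\Sens_\eta(m_N)\ge\varepsilon\qquad\text{at }\eta=\exp(-c\varepsilon^{-1/2}).
\]
Some such sequence satisfies $\limsup_N\Sens_\eta(m_N)\le\varepsilon^2$ at $\eta=\exp(-C\varepsilon^{-1/2})$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $m$ is $L$-Lipschitz in $G$ for the unnormalized Euclidean norms, as in \cite{HS21}, then its Jacobian has rank at most $N$, so $\Inf(m)\le L^2$. Accuracy $\varepsilon$ therefore forces $L\ge\exp(c\varepsilon^{-1/2})$. Part (1) also covers clipped degree-$D$ polynomials with random coefficients and $\E\|F\|_N^2\le K$, since their influence is at most $KD$.
\end{remark}

\subsection{An Algorithm of Optimal Stability}

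Fix $p\ge2$. For $0\le k\le p$ set
\begin{equation}\label{eq:grid}
y_k=1-\frac{k}{p+1},\qquad t_k=1-y_k^{3/4},
\end{equation}
and let $\delta_k=t_k-t_{k-1}$. Let $T_k(x,\cdot)$ be the nondecreasing map that sends the standard Gaussian law to the law at time $t_k$ of the diffusion \eqref{eq:sde} started from $x$ at time $t_{k-1}$.

The seed is a standard Gaussian vector $z_1\in\R^N$. Starting from $x_0=m_0=0$, the algorithm iterates
\begin{equation}\label{eq:amp}
\begin{gathered}
x_k=T_k(x_{k-1},z_k),\qquad m_k=u(t_k,x_k),\\
z_{k+1}=\frac{A(m_k-m_{k-1})}{\sqrt{\delta_k}}-\frac{b_k(m_{k-1}-m_{k-2})}{\sqrt{\delta_k\delta_{k-1}}},
\end{gathered}
\end{equation}
and returns $m_p$. The last term is absent for $k=1$. The constants $b_k$ are defined in \eqref{eq:bk}. This is incremental AMP \cite{Montanari,EMS}, with the Euler step replaced by an exact monotone transition and with a graded time grid.

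\begin{proposition}\label{prop:amp}
For all $p\ge2$ and $\eta\in(0,1)$,
\[
\lim_{N\to\infty}\En(m_p)\ge\Ps-\frac Cp,\qquad\lim_{N\to\infty}\Sens_\eta(m_p)^2\le e^{C\sqrt p}\,\eta .
\]
\end{proposition}

The proof is in Appendix~\ref{app:amp}.

\section{Proof Ideas}\label{sec:ideas}

\subsection{Where the Rate Comes From}

The energy of an algorithm is the correlation between a typical output coordinate and its Onsager-corrected local field, and this field is Gaussian. If the disorder is revealed gradually, the field becomes a Brownian motion once time is measured by its variance. By Lemma~\ref{lem:stab}, a near-optimal output must then resemble $M$. In particular, the part of the field revealed at time $t$ must enter the output with coefficient close to $\chi(t)$.

The coefficients are fixed by the algorithm, but we may choose the order of revelation. Under a random order, a component of degree $d$ appears when a fraction of order $1/d$ of the disorder remains hidden. Components of comparable degree thus appear in no definite order. There are only $O(\log D)$ classes of comparable degrees, so the time at which a typical component appears fluctuates by at least $c/\log D$. Since $\chi$ is strictly decreasing, no fixed coefficient suits all orders. The resulting loss is the square of this fluctuation. On the sphere the analogue of $\chi$ is constant, and the obstruction disappears.

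\subsection{Reduction to a Single Coordinate}

To make this precise, we split the disorder into $n$ independent blocks. Let $\Omega$ be the probability space of independent uniform variables $\zeta=(\zeta_S)_{S\subseteq[n]}$. Put $\cG_S=\sigma(\zeta_T:T\subseteq S)$ and $\E_S=\E[\,\cdot\mid\cG_S]$. Note that $\E_S\E_T=\E_{S\cap T}$.

\begin{definition}\label{def:pair}
An \emph{$n$-block pair} consists of $f,g\in L^2(\Omega)$ such that:
\begin{enumerate}
\item $|f|\le1$;
\item the family $(\E_Sg)_{S\subseteq[n]}$ is centered and jointly Gaussian, and $\|\E_Sg\|^2=\theta_S:=\frac{|S|}{n}\|\E_Sf\|^2$;
\item for $S\subseteq T$, the variable $\E_Tg-\E_Sg$ is independent of $\cG_S$.
\end{enumerate}
We associate with the pair the numbers
\[
w_a=\frac1n+\|f-\E_{[n]\setminus\{a\}}f\|^2,\qquad W=\sum_{a=1}^nw_a,\qquad\iota=\sum_{a=1}^nw_a^2 .
\]
\end{definition}

Here $f$ stands for an output coordinate and $g$ for its corrected field. The number $W$ plays the role of the degree, and $\iota$ is small when no single block matters much.

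\begin{proposition}\label{prop:limit}
For all $D,n\ge2$ there is a random $n$-block pair $(f,g)$ such that, with $\mathbf E$ denoting the average over the choice of the pair,
\[
\mathbf E\,\E[fg]=\limsup_{N\to\infty}\Best_N(D),\qquad\mathbf EW\le1+2D,\qquad\mathbf E\iota\le\frac{2+8D^29^D}{n}.
\]
\end{proposition}

The proof, in Appendix~\ref{app:limit}, runs the polynomial on an array of correlated instances, as in ensemble overlap gap arguments \cite{CGPR,HS21}. It describes the limit through the Aldous--Hoover theorem, as Panchenko \cite{Panchenko} did for spin distributions.

\subsection{The Cost of a Random Order}

\begin{proposition}\label{prop:order}
For each $\overline W\ge2$ there is $\iota_0(\overline W)>0$ such that every $n$-block pair satisfies
\[
\E[fg]\le\Ps+C\sqrt\iota-\frac{c}{\log^2\overline W}\,\mathbf 1\{W\le\overline W,\ \iota\le\iota_0(\overline W)\}.
\]
\end{proposition}

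This is proved in Appendix~\ref{app:order}. The idea of revealing the disorder gradually and viewing one coordinate as a controlled diffusion also appears in work of Huang, Sellke and Sun on Lipschitz algorithms for the random perceptron. The step that produces the rate here is the comparison of two different orders.

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:order} to the pair of Proposition~\ref{prop:limit}, with $\overline W=4(1+2D)$. As $n\to\infty$ we have $\mathbf E\sqrt\iota\to0$, and by Markov's inequality the indicator has mean at least $3/4-o(1)$. This gives the last inequality of the theorem.

For the first inequality, Lemma~\ref{lem:trunc} and Proposition~\ref{prop:amp} give
\[
\liminf_N\Best_N(D)\ge\Ps-\frac Cp-3\big(e^{C\sqrt p}/D\big)^{1/2}.
\]
For large $D$, take $p=\lfloor c\log^2D\rfloor$ with $c$ so small that $e^{C\sqrt p}\le\sqrt D$. For bounded $D$, use $\Best_N(D)\ge0$.
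\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $c_0$ be the constant $c$ of Theorem~\ref{thm:main}. For (1), Lemma~\ref{lem:trunc} at degree $D^K$ gives
\[
\limsup_N\En(m_N)\le\Ps-\frac{c_0}{K^2\log^2D}+3\sqrt{2D^{1-K}} .
\]
If $K$ is a large absolute constant, the last term is at most half of the preceding one for all $D\ge2$.

For (2), take $D=\lfloor\exp(\sqrt{c_0/(4\varepsilon)})\rfloor$. Then $\limsup_N\Best_N(D)\le\Ps-4\varepsilon$, so Lemma~\ref{lem:trunc} gives $\liminf_N\Sens_{1/D}(m_N)\ge\varepsilon$. The first claim follows by monotonicity in $\eta$. The second is Proposition~\ref{prop:amp} with $p=\lceil C/\varepsilon\rceil$.
\end{proof}

\section{Conclusion and Future Work}

The SK model has no overlap gap, yet stable algorithms approach its ground state energy only at the rate $1/\log^2D$. Several questions remain. We have not matched the constants in Theorem~\ref{thm:main}. We send $N$ to infinity first, and make no claim for degrees that grow with $N$. For Lipschitz constants we prove only the lower bound, since Proposition~\ref{prop:amp} controls random rather than worst-case perturbations. It would also be interesting to find the rate at the algorithmic threshold of general mixed spin glasses.

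\appendix

\section{Estimates for the Parisi Diffusion}\label{app:parisi}

\subsection{Proof of Lemma~\ref{lem:stab}}

Let $Y_t=B_t+\int_0^t\gamma(s)V_s\dd s$ and $J=\int_0^1\gamma(t)\,\E(V_t-u(t,Y_t))^2\dd t$. Apply It\^o's formula to $\Phi(t,Y_t)$ on $[0,T]$ and let $T\uparrow1$. This is allowed because $|u|,|V|\le1$ and $\gamma$ is integrable. We get
\[
\E|Y_1|=\Phi(0,0)+\frac12\int_0^1\gamma(t)\,\E V_t^2\dd t-\frac J2 .
\]
On the other hand, $\E|Y_1|\ge\E[\sigma Y_1]=\E[\sigma B_1]+\int_0^1\gamma(t)\,\E V_t^2\dd t$. Hence
\begin{equation}\label{eq:verif}
\E[\sigma B_1]\le\Ps-\frac12\int_0^1\gamma(t)(\E V_t^2-t)\dd t-\frac J2 .
\end{equation}

For $\sigma=M_1$ we have $V=M$, $Y=X$ and $J=0$. By convexity of $\Phi$, $M_1=\operatorname{sign}X_1$ whenever $X_1\ne0$. So \eqref{eq:verif} is an equality, and $\Ps=\E[M_1B_1]=\int_0^1\chi$.

In general, \eqref{eq:verif} gives $J\le2(\Ps-\E[\sigma B_1])+C\mu$. On $[0,3/4]$ the function $\gamma$ is bounded and $u$ is Lipschitz in $x$. Gr\"onwall's inequality therefore gives
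\[
|Y_t-X_t|\le C\int_0^t\gamma(s)\,|V_s-u(s,Y_s)|\dd s ,
\]
so $\E(Y_t-X_t)^2\le CJ$ for $t\le3/4$. Since $\gamma(1/2)>0$, it follows that $\int_{1/2}^{3/4}\E(V_t-M_t)^2\dd t\le CJ$. The integrand is nondecreasing because $V-M$ is a martingale, and the lemma follows. \qed

\subsection{Proof of Lemma~\ref{lem:growth}}

\paragraph*{Bounds on $\gamma$ and $\chi$} Since $M_1\in\{-1,1\}$, we have $\E|M_1-M_t|=\E(1-M_t^2)=1-t$. Also $|M_1-M_t|\le2$. H\"older's inequality with exponents $30/29$ and $30$ gives
\[
\int_t^1\chi=\E[(M_1-M_t)(B_1-B_t)]\le C(1-t)^{29/30+1/2}=C(1-t)^{22/15}.
\]
As $\chi$ is nonnegative and nonincreasing, $\chi(1-)=0$, and so $\chi(t)=\int_t^1\gamma$. Then $\int_t^1\chi\ge\gamma(t)(1-t)^2/2$. This bounds $\gamma$, and integrating bounds $\chi$.

\paragraph*{Bounds on the derivatives} Fix $t$ and let $s_0=c_1(1-t)^{16/15}$. Put $v(s,y)=u(t+s_0(1-s),\sqrt{s_0}\,y)$ for $s\in[0,1]$. Then
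\[
v_s=\tfrac12v_{yy}+a(s)\,vv_y,\qquad|v|\le1,
\]
and $|a|\le1/10$ if $c_1$ is a small enough constant. The heat semigroup satisfies $\|\partial_yP_s\varphi\|_\infty\le s^{-1/2}\|\varphi\|_\infty$.

The quantity $K_1=\sup_s\sqrt s\,\|v_y(s)\|_\infty$ is finite by Fact~\ref{fact:parisi}. Duhamel's formula gives $K_1\le1+\pi K_1/10$, so $K_1\le2$. Hence $w=v_y$ satisfies $|w|\le3$ for $s\in[1/2,1]$.

Next, $w_s=\frac12w_{yy}+a(w^2+vw_y)$. Duhamel's formula from time $1/2$ shows that $K_2=\sup_{s\ge1/2}\sqrt{s-1/2}\,\|w_y(s)\|_\infty$ satisfies $K_2\le3+(9+\pi K_2)/10$. So $K_2\le6$. At $s=1$ these bounds read $\|u_x(t,\cdot)\|_\infty\le Cs_0^{-1/2}$ and $\|u_{xx}(t,\cdot)\|_\infty\le Cs_0^{-1}$. \qed

\section{Reduction to Block Pairs (Proposition~\ref{prop:limit})}\label{app:limit}

Choose admissible polynomials $F=F_N$ and a subsequence along which $\En(\clip F)$ converges to $\limsup_N\Best_N(D)$. Write $m=\clip F$. Then $\E\|\nabla m\|^2\le\E\|\nabla F\|^2\le DN$.

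\subsection{The Corrected Field}

For a matrix-valued function $U(G)$, let $\Div U=\sum_e(G_eU_e-\partial_eU_e)$, where $e$ ranges over $[N]^2$. For $U$ in the Gaussian Sobolev space $W^{1,2}$ one has \cite[Section 1.3]{Nualart}
\begin{equation}\label{eq:skor}
\E(\Div U)^2=\E\|U\|^2+\E\sum_{e,e'}\partial_eU_{e'}\,\partial_{e'}U_e .
\end{equation}
With $\mathbf e_i$ the $i$th basis vector, define
\[
h_i=\frac{\Div(\mathbf e_im^\top+m\mathbf e_i^\top)}{\sqrt{2N}}=(Am)_i-\frac1{\sqrt{2N}}\sum_j(\partial_{ij}m_j+\partial_{ji}m_j).
\]
Gaussian integration by parts gives $\E H(m)=(2N)^{-1/2}\,\E\sum_{i,j}m_i(\partial_{ij}m_j+\partial_{ji}m_j)$. Since $\ip m{Am}=2H(m)$, we obtain
\begin{equation}\label{eq:energy}
\En(m)=\E\ip mh_N .
\end{equation}

Let $I=\{i_1,i_2\}$, where $i_1,i_2$ are independent and uniform in $[N]$. Let $\mathcal C_I$ be the set of entries whose row or column lies in $I$. Let $m^I(G)$ be the conditional expectation of $m$ given the entries outside $\mathcal C_I$, and put $\kappa_I=\E_G\sum_{e\in\mathcal C_I}\|\partial_em\|^2$. The average of $\kappa_I$ over $I$ is at most $4D$. The Gaussian Poincar\'e inequality gives $\E_G\|m-m^I\|^2\le\kappa_I$.

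For $i\in I$ and $v=m-m^I$, we have $h_i-(Am^I)_i=\Div(\mathbf e_iv^\top+v\mathbf e_i^\top)/\sqrt{2N}$. Only $e,e'\in\mathcal C_I$ contribute to \eqref{eq:skor}, and $\partial_ev=\partial_em$ for such $e$. So the second moment of this difference over $G$ is at most $8\kappa_I/(2N)$. Averaging over $I$,
\begin{equation}\label{eq:cavity}
\E\|m-m^I\|_N^2\le\frac{4D}N,\qquad\E\big(h_{i_\ell}-(Am^I)_{i_\ell}\big)^2\le\frac{16D}{N}\quad(\ell=1,2).
\end{equation}
In particular, $\E\|h\|_N^2$ is bounded in $N$.

\subsection{An Array of Correlated Instances}

Let $G^{a,j}$, for $a\in[n]$ and $j\in\N$, be independent copies of $G$. For $\alpha\in\N^n$ put $G^\alpha=n^{-1/2}\sum_aG^{a,\alpha_a}$, and let $A^\alpha,m^\alpha,h^\alpha$ be the corresponding objects. Write
\[
S(\alpha,\beta)=\{a:\alpha_a=\beta_a\},\qquad\rho_{\alpha\beta}=|S(\alpha,\beta)|/n .
\]

\begin{lemma}\label{lem:clt}
For finitely supported real coefficients $(\lambda_\alpha)$, put
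\[
e_i=\exp\Big(\mathrm i\sum_\alpha\lambda_\alpha h_i^\alpha\Big),\qquad\psi=\exp\Big(-\frac12\sum_{\alpha,\beta}\lambda_\alpha\lambda_\beta\rho_{\alpha\beta}\ip{m^\alpha}{m^\beta}_N\Big).
\]
Then $\E|N^{-1}\sum_ie_i-\psi|^2\to0$.
\end{lemma}

\begin{proof}
The quantity equals $\E[(e_{i_1}-\psi)(\overline{e_{i_2}}-\psi)]$, and $i_1\ne i_2$ with probability $1-1/N$. By \eqref{eq:cavity}, at a cost of $o(1)$ we may replace $m^\alpha$ by $x^\alpha=m^I(G^\alpha)$ in $\psi$, and $h_i^\alpha$ by $(A^\alpha x^\alpha)_i$ for $i\in I$.

Condition on $I$ and on the entries outside $\mathcal C_I$ of all the matrices $G^{a,j}$. This fixes every $x^\alpha$. The variables $(A^\alpha x^\alpha)_i$, $i\in I$, are then centered and jointly Gaussian, with
\[
\operatorname{Cov}\big((A^\alpha x^\alpha)_i,(A^\beta x^\beta)_{i'}\big)=\rho_{\alpha\beta}\big(\mathbf 1\{i=i'\}\ip{x^\alpha}{x^\beta}_N+x^\alpha_{i'}x^\beta_i/N\big).
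\]
So for $i_1\ne i_2$ the conditional expectation of the product is $O(1/N)$.
\end{proof}

Suppose $\alpha$ and $\beta$ differ in exactly one position, and let $d=\|m^\alpha-m^\beta\|_N^2$. Then $d\le\|F(G^\alpha)-F(G^\beta)\|_N^2$, and the right side has mean at most $2D/n$ by the Hermite expansion. A Gaussian polynomial $P$ of degree at most $D$ satisfies $(\E P^4)^{1/2}\le3^D\E P^2$ \cite[Chapter 5]{Janson}. Applying this to each coordinate and using Minkowski's inequality,
\begin{equation}\label{eq:dist}
\E d\le2D/n,\qquad\E d^2\le9^D(2D/n)^2 .
\end{equation}

Now let $i_1,i_2,\dots$ be independent and uniform in $[N]$. The array $(m^\alpha_{i_\ell},h^\alpha_{i_\ell})_{\alpha\in\N^n,\ell\in\N}$ is tight. It is also \emph{separately exchangeable}: its law is invariant under permuting the values of any one of its $n+1$ indices. Pass to a further subsequence along which it converges in law. The limit is again separately exchangeable.

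By the Aldous--Hoover theorem \cite[Corollary 7.23]{Kallenberg}, the limit has the law of
\[
\big(f_{z_\alpha}(\zeta_{\alpha,\ell}),\,g_{z_\alpha}(\zeta_{\alpha,\ell})\big),\qquad z_\alpha=(\xi^S_{\alpha|S})_{S\subseteq[n]},\quad\zeta_{\alpha,\ell}=(\zeta^S_{\alpha|S,\ell})_{S\subseteq[n]} .
\]
Here $(z,\zeta)\mapsto(f_z(\zeta),g_z(\zeta))$ is measurable, $\alpha|S$ is the restriction of $\alpha$ to $S$, and all the $\xi$ and $\zeta$ variables are independent and uniform. For almost every $z$ we have $|f_z|\le1$, and $g_z\in L^2(\Omega)$ by Fatou's lemma.

Let $\alpha^0=(1,\dots,1)$. Our random pair is $(f,g)=(f_{z_{\alpha^0}},g_{z_{\alpha^0}})$. Abbreviate $\zeta_\alpha=\zeta_{\alpha,1}$.

\subsection{Properties of the Limit}

\paragraph*{Energy and influences} The first claim of the proposition follows from \eqref{eq:energy}, since the fields are bounded in $L^2$.

The two moments in \eqref{eq:dist} are expectations of bounded continuous functions of one and two sampled coordinates. They therefore pass to the limit, where $d$ becomes $\E_\zeta(f_{z_\alpha}(\zeta_\alpha)-f_{z_\beta}(\zeta_\beta))^2$. Take $\alpha=\alpha^0$ and let $\beta$ differ from it only at $a$. The two terms are conditionally independent given the $\zeta$ variables they share. Hence $d\ge\|f-\E_{[n]\setminus\{a\}}f\|^2$, and the bounds on $\mathbf EW$ and $\mathbf E\iota$ follow.

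\paragraph*{Gaussianity given $\xi$} In Lemma~\ref{lem:clt}, replace all averages over $[N]$ by averages over $i_1,\dots,i_L$. The mean square error is then $O(1/L)+o(1)$, and it is the expectation of a bounded continuous function of the array. Let $N\to\infty$ and then $L\to\infty$. Given $\xi$, the columns indexed by $\ell$ are i.i.d. Using rational $\lambda$, we conclude that for almost every $\xi$ the family $(g_{z_\alpha}(\zeta_\alpha))_\alpha$ is centered Gaussian, with covariance
\begin{equation}\label{eq:cov}
\rho_{\alpha\beta}\,\E_\zeta[f_{z_\alpha}(\zeta_\alpha)f_{z_\beta}(\zeta_\beta)]=\rho_{\alpha\beta}\,\E\big[\E_Sf_{z_\alpha}\cdot\E_Sf_{z_\beta}\big],\qquad S=S(\alpha,\beta).
\end{equation}

\paragraph*{Freezing the global variables} For $S\subsetneq[n]$ and $j\ge1$, let $\alpha^{S,j}$ agree with $\alpha^0$ on $S$ and use, outside $S$, labels that no other of these indices uses. Two distinct indices $\alpha^{S,j}$ and $\alpha^{T,k}$ agree exactly on $S\cap T$.

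For fixed $S$, the pairs $(f_{z_\alpha},g_{z_\alpha})$ with $\alpha=\alpha^0,\alpha^{S,1},\alpha^{S,2},\dots$ are conditionally i.i.d.\ in the separable space $L^2(\Omega)^2$. Almost surely, therefore, every neighborhood of the first term $(f,g)$ contains infinitely many later terms.

Fix such a $\xi$ for which \eqref{eq:cov} also holds. For each $S$, select any finite number of indices $\alpha^{S,j}$ whose pairs lie within $\varepsilon$ of $(f,g)$. The joint law of the corresponding $\zeta_\alpha$ does not depend on which $j$ were selected. Letting $\varepsilon\to0$ in \eqref{eq:cov}, we find that
\[
g(\zeta_{\alpha^0}),\qquad g(\zeta_{\alpha^{S,j}})\quad(S\subsetneq[n],\ j\ge1)
\]
form a centered Gaussian family in which indices $\alpha,\beta$ have covariance $\theta_{S(\alpha,\beta)}$.

\paragraph*{Verification of Definition~\ref{def:pair}} The average of $g(\zeta_{\alpha^{S,j}})$ over $j\le J$ converges in $L^2$ to $(\E_Sg)(\zeta_{\alpha^0})$ as $J\to\infty$. This proves property (2).

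The variables $g(\zeta_{\alpha^{S,j}})-(\E_Sg)(\zeta_{\alpha^0})$, $j\ge1$, are jointly Gaussian and uncorrelated, hence i.i.d. They are also conditionally i.i.d.\ given $\cG_S$. The law of large numbers, applied in both ways, shows that their conditional law equals their unconditional law. Thus $g-\E_Sg$ is a Gaussian variable independent of $\cG_S$.

For $S\subseteq T$, write $g-\E_Sg=(g-\E_Tg)+(\E_Tg-\E_Sg)$. The first summand is independent of $\cG_T$ and has a nonvanishing characteristic function. So the conditional characteristic function of the second summand given $\cG_S$ is deterministic. This is property (3). \qed

\section{The Random Order Bound (Proposition~\ref{prop:order})}\label{app:order}

Let $\tau=\theta_{[n]}=\|f\|^2=\|g\|^2\le1$. If $\tau\le1/2$, then $\E[fg]\le1/2<\Ps$, and the claim holds for small $c$. Assume from now on that $\tau>1/2$.

Consider the Hoeffding components $g^S=\sum_{T\subseteq S}(-1)^{|S\setminus T|}\E_Tg$. They are orthogonal and jointly Gaussian, with $\E_Sg=\sum_{T\subseteq S}g^T$ and $g^\emptyset=0$. Put $v_S=\|g^S\|^2$. When $v_S>0$, put $\beta_S=\E[fg^S]/v_S$. Sums over $S$ below are restricted to $v_S>0$.

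By the definition of $\theta_S$, for $a\notin S$,
\begin{equation}\label{eq:incr}
0\le\theta_{S\cup\{a\}}-\theta_S\le\frac1n+\|\E_{S\cup\{a\}}f\|^2-\|\E_Sf\|^2\le w_a .
\end{equation}
In particular,
\begin{equation}\label{eq:meandeg}
\sum_S|S|\,v_S=\sum_a\big(\theta_{[n]}-\theta_{[n]\setminus\{a\}}\big)\le W .
\end{equation}

\subsection{One Order}

Fix an order on $[n]$. Let $S_k$ consist of its first $k$ elements, and put $s_k=\theta_{S_k}$. By \eqref{eq:incr}, $s_k-s_{k-1}\le\sqrt\iota$. For a nonempty set $S$, let $k(S)$ be the least $k$ with $S\subseteq S_k$. We call $T_S=s_{k(S)}$ the time at which $S$ is revealed.

\begin{lemma}\label{lem:oneorder}
There is an absolute constant $C_0$ such that $\Gamma=\Ps-\E[fg]+C_0\sqrt\iota$ is nonnegative and, for every order,
\[
\sum_Sv_S\big(\beta_S-\chi(T_S)\big)^2\,\mathbf 1\{T_S\le1/2\}\le C\,\Gamma .
\]
\end{lemma}

\begin{proof}
Set $B_{s_k}=\E_{S_k}g$. Interpolate with independent Brownian bridges, and continue after time $\tau$ with an independent Brownian motion. Let $\sigma\in\{-1,1\}$ be a randomized rounding of $f$, so that $\E[\sigma\mid\zeta,B]=f$.

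For $s_k\le t<s_{k+1}$, let $\cF_t$ be generated by $\cG_{S_k}$ and the path of $B$ up to time $t$. For $t\ge\tau$, let it be generated by $\zeta$, $\sigma$ and that path. By properties (2) and (3) of Definition~\ref{def:pair}, $B$ is an $(\cF_t)$-Brownian motion. Also $\E[\sigma B_1]=\E[fg]$.

Let $V_t=\E[\sigma\mid\cF_t]$. For $s_k\le t<s_{k+1}$,
\[
\E V_t^2\ge\|\E_{S_k}f\|^2\ge s_k\ge t-\sqrt\iota .
\]
For $t\ge\tau$ we have $\E V_t^2=1$. So Lemma~\ref{lem:stab} applies with $\mu=\sqrt\iota$. We choose $C_0$ large enough that $\Gamma\ge\sqrt\iota$.

Let $\kappa$ be the largest index with $s_\kappa\le1/2$. Then $V_{s_\kappa}=\E_{S_\kappa}f$. Since $V-M$ is a martingale,
\begin{equation}\label{eq:close}
\|\E_{S_\kappa}f-M_{s_\kappa}\|^2\le C\,\Gamma .
\end{equation}

Take $S$ with $v_S>0$ and $T_S\le1/2$. Then $k=k(S)\le\kappa$, and so $\E[g^S\,\E_{S_\kappa}f]=v_S\beta_S$. The variable $g^S$ and the path $B$ are jointly Gaussian. Comparing covariances gives
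\[
\E[g^S\mid B]=\frac{v_S}{s_k-s_{k-1}}\,(B_{s_k}-B_{s_{k-1}}).
\]
Since $M$ is a function of $B$, identity \eqref{eq:ident} yields $\E[g^SM_{s_\kappa}]=v_S\bar\chi_k$, where $\bar\chi_k$ is the average of $\chi$ over $[s_{k-1},s_k]$. Bessel's inequality for the orthogonal family $(g^S)$ and \eqref{eq:close} now give
\[
\sum_Sv_S(\beta_S-\bar\chi_{k(S)})^2\,\mathbf 1\{T_S\le1/2\}\le C\,\Gamma .
\]
Finally, $\chi$ is Lipschitz on $[0,1/2]$, so $(\bar\chi_{k(S)}-\chi(T_S))^2\le C\min(\iota,1)\le C\,\Gamma$.
\end{proof}

The inequality $\Gamma\ge0$ proves the proposition when the indicator vanishes. Assume now that $W\le\overline W$ and $\iota\le\iota_0$, where
\[
\Lambda=2+\log(2\overline W),\qquad K=\lceil2^{15}\Lambda\rceil,\qquad\iota_0=(16K)^{-4}.
\]

\subsection{Two Random Orders}

Order $[n]$ according to independent uniform labels $U_1,\dots,U_n$. Take a second, independent order with labels $U'_a$. Independently of both, sample $S$ with probability $v_S/\tau$. Let $T$ and $T'$ be the times at which $S$ is revealed in the two orders. The coefficient $\beta_S$ is the same for both orders, so Lemma~\ref{lem:oneorder} gives
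\begin{equation}\label{eq:two}
\E\big[(\chi(T)-\chi(T'))^2\,\mathbf 1\{T,T'\le1/2\}\big]\le C\,\Gamma .
\end{equation}
It remains to show that $T$ and $T'$ differ by at least $c/\Lambda$ with constant probability.

\paragraph*{A deterministic clock} Let $\vartheta(r)=\theta_{\{a:U_a\le r\}}$ and $R=\max_{a\in S}U_a$, so that $T=\vartheta(R)$. The mean of $\vartheta(r)$ is
\[
\bar\vartheta(r)=\sum_Qv_Q\,r^{|Q|}=\tau\,\P(R\le r).
\]
This function is continuous and strictly increasing. Hence $\bar T=\bar\vartheta(R)$ is uniform on $(0,\tau)$. Define $R'$ and $\bar T'$ in the same way from the second order.

By \eqref{eq:incr} and the Efron--Stein inequality, $\operatorname{Var}\vartheta(r)\le\iota$. Let $\epsilon=\iota^{1/4}\le1/(16K)$. Apply Chebyshev's inequality at the at most $1/\epsilon$ points where $\bar\vartheta$ is a positive multiple of $\epsilon$. By monotonicity, $\sup_r|\vartheta(r)-\bar\vartheta(r)|\le2\epsilon$ except with probability $\iota/\epsilon^3=\epsilon$. Therefore
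\begin{equation}\label{eq:clock}
\P\big(|T-\bar T|\le2\epsilon,\ |T'-\bar T'|\le2\epsilon\big)\ge1-2\epsilon .
\end{equation}

\paragraph*{Anti-concentration} Let $L'=-\log(-\log R')$. Given $S$ and the first order, $L'$ is $\log|S|$ plus a standard Gumbel variable. Its conditional density is therefore at most $1$. By \eqref{eq:meandeg} and Jensen's inequality, $\E|L'|\le\log(W/\tau)+2\le\Lambda$.

Divide $(0,\tau)$ into $K$ equal cells. The variable $\bar T'$ is an increasing function of $L'$. Let $\ell_j$ be the length of the set of values of $L'$ in $[-64\Lambda,64\Lambda]$ that are sent to cell $j$, and put $\ell_0=\ell_{K+1}=0$. Then $\sum_j\ell_j=128\Lambda$. If $|\bar T-\bar T'|\le\tau/K$, the two points lie in equal or adjacent cells. Since $\bar T$ is uniform,
\[
\P\big(|\bar T-\bar T'|\le\tau/K\big)\le\P(|L'|>64\Lambda)+\frac1K\sum_{j=1}^K(\ell_{j-1}+\ell_j+\ell_{j+1})\le\frac1{64}+\frac{384\Lambda}K\le\frac1{32}.
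\]

\paragraph*{Conclusion} Given $S$, the variables $\bar T$ and $\bar T'$ are i.i.d. By Jensen's inequality, both lie in $[1/8,3/8]$ with probability at least $(1/4)^2=1/16$. Combine this with the last display and \eqref{eq:clock}. With probability at least $1/64$,
\[
T,T'\in[1/10,1/2]\qquad\text{and}\qquad|T-T'|\ge\frac1{2K}-4\epsilon\ge\frac1{4K}.
\]
On this event $|\chi(T)-\chi(T')|\ge\gamma(1/10)/(4K)$, because $\chi'=-\gamma$. Since $\gamma(1/10)>0$, inequality \eqref{eq:two} gives $\Gamma\ge c/K^2\ge c/\log^2\overline W$. \qed

\section{Analysis of the Algorithm (Proposition~\ref{prop:amp})}\label{app:amp}

For the grid \eqref{eq:grid}, we have $1/(p+1)\le y_k\le y_{k-1}\le2y_k$ for $1\le k\le p$. Elementary calculus gives
\begin{equation}\label{eq:steps}
\delta_k\le\frac{y_k^{-1/4}}p,\qquad0\le\delta_k-\delta_{k-1}\le\frac{y_k^{-5/4}}{p^2}\ \ (k\ge2),\qquad\ell(t_k)=y_k^{-2/5}.
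\end{equation}
Also $\sum_{k=1}^py_k^{-a}\le p/(1-a)$ for $0<a<1$. By Lemma~\ref{lem:growth},
\[
\lambda_k:=\int_{t_{k-1}}^{t_k}\gamma(t)\,\|u_x(t,\cdot)\|_\infty\dd t\le C\delta_k\,y_k^{-4/5}.
\]

\subsection{The Transition Maps}

\begin{lemma}\label{lem:T}
For $x\ge x'$ we have $x-x'\le T_k(x,z)-T_k(x',z)\le e^{\lambda_k}(x-x')$. The map $T_k(x,\cdot)$ is $e^{\lambda_k}\sqrt{\delta_k}$-Lipschitz.
\end{lemma}

\begin{proof}
The drift in \eqref{eq:sde} is nondecreasing and Lipschitz in $x$. So two solutions started from $x$ and $x'$ and driven by the same noise differ at time $t_k$ by an amount in $[x-x',e^{\lambda_k}(x-x')]$. These inequalities pass to the quantiles, which proves the first claim.

By Gr\"onwall's inequality, the solution at time $t_k$ is a function of the driving path with Lipschitz constant $L=e^{\lambda_k}\sqrt{\delta_k}$ in the Cameron--Martin norm. The Gaussian isoperimetric inequality \cite{Borell} then gives $T_k(x,z+r)\le T_k(x,z)+Lr$ for $r\ge0$.
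\end{proof}

Let $Z_1,Z_2,\dots$ be independent standard Gaussians. Define $\mathsf X_0=0$, $\mathsf X_k=T_k(\mathsf X_{k-1},Z_k)$, and
\begin{equation}\label{eq:bk}
\mathsf M_k=u(t_k,\mathsf X_k),\qquad\Delta_k=\mathsf M_k-\mathsf M_{k-1},\qquad b_k=\E[\Delta_kZ_k].
\end{equation}
The chain $(\mathsf X_k)$ has the law of $(X_{t_k})$. So the $\Delta_k$ are martingale differences with $\E\Delta_k^2=\delta_k$.

Given $\mathsf X_{k-1}$, the increment $\Delta_k$ is a nondecreasing function of $Z_k$. The monotone coupling maximizes covariance among couplings with given marginals. Comparing it with the coupling provided by the diffusion,
\begin{equation}\label{eq:rearr}
b_k\ge\frac{\E[(M_{t_k}-M_{t_{k-1}})(B_{t_k}-B_{t_{k-1}})]}{\sqrt{\delta_k}}=\sqrt{\delta_k}\,\chi_k,\qquad\chi_k:=\frac1{\delta_k}\int_{t_{k-1}}^{t_k}\chi .
\end{equation}

\subsection{State Evolution and Energy}

Let $A'$ be formed from $G'=\rho G+\sqrt{1-\rho^2}\,\widetilde G$, where $\rho=1-\eta$. We need state evolution \cite{Bolthausen,BM} for two correlated runs. The following form is the master theorem of \cite[Theorem 2.10]{Yang}, applied to the matrices $G,\widetilde G$ and their transposes.

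\begin{fact}\label{fact:se}
Let $\varphi_k:\R^k\to\R$ be Lipschitz. Define a centered Gaussian family $(Z_k,Z'_k)_{k\ge1}$ by letting $Z_1=Z_1'$ be standard and independent of the rest, and
\[
\E Z_{j+1}Z_{k+1}=\E Z'_{j+1}Z'_{k+1}=\E\varphi_j(Z)\varphi_k(Z),\qquad\E Z_{j+1}Z'_{k+1}=\rho\,\E\varphi_j(Z)\varphi_k(Z').
\]
Suppose that $(Z_k)$ is nondegenerate. Starting from a standard Gaussian vector $z_1=z_1'$, let
\[
z_{k+1}=A\varphi_k(z_1,\dots,z_k)-\sum_{j=2}^k\E[\partial_j\varphi_k(Z)]\,\varphi_{j-1}(z_1,\dots,z_{j-1}),
\]
and define $z'_{k+1}$ in the same way with $A'$. Then the coordinate average of any continuous, polynomially bounded function of finitely many $z_k,z_k'$ converges in probability to its expectation under $(Z,Z')$.
\end{fact}

Take $\varphi_k=\Delta_k/\sqrt{\delta_k}$, which is Lipschitz by Lemma~\ref{lem:T}. Primes denote the quantities \eqref{eq:bk} computed from $Z'$.

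We claim that the pairs $(Z_k,Z_k')$ are independent across $k$ and have standard marginals. If this holds up to step $k$, then $\Delta_j$ and $\Delta'_j$, for $j\le k$, are martingale differences in the joint filtration. Increments at different times are then uncorrelated, and the claim holds at step $k+1$. Moreover, $r_k=\E Z_kZ_k'$ satisfies
\begin{equation}\label{eq:rk}
r_1=1,\qquad r_{k+1}=\rho\,\E[\Delta_k\Delta_k']/\delta_k .
\end{equation}
By Stein's lemma, $\E\partial_j\Delta_k=\E[Z_j\Delta_k]$, which vanishes for $j<k$ and equals $b_k$ for $j=k$. So the iteration of Fact~\ref{fact:se} is exactly \eqref{eq:amp}.

Write $H(m_p)=\frac12\sum_k\ip{m_p}{A(m_k-m_{k-1})}$ and substitute \eqref{eq:amp}. We have $\E[\mathsf M_pZ_k]=b_k$ for $k\le p$, $\E[\mathsf M_pZ_{p+1}]=0$, and $\E[\mathsf M_p\Delta_k]=\delta_k$. Since $|H(m_p)|/N\le\|A\|_{\rm op}$ is uniformly integrable,
\[
\lim_N\En(m_p)=\sum_{k=2}^p\sqrt{\delta_{k-1}}\,b_k\ge\sum_{k=2}^p\delta_{k-1}\chi_k .
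\]
The inequality uses \eqref{eq:rearr} and $\delta_k\ge\delta_{k-1}$. Now use $\Ps=\int_0^1\chi$, the bound $\chi_k\le Cy_k^{7/20}$ from Lemma~\ref{lem:growth}, and \eqref{eq:steps}:
\begin{align*}
\Ps-\lim_N\En(m_p)&\le\delta_1\chi_1+\sum_{k=2}^p(\delta_k-\delta_{k-1})\chi_k+\int_{t_p}^1\chi\\
&\le\frac Cp+\frac C{p^2}\sum_{k=2}^py_k^{-9/10}+Cp^{-11/10}\le\frac Cp .
\end{align*}

\subsection{Sensitivity}

Let $Z,Z'$ be standard Gaussians with correlation $r$, and let $\phi,\psi$ be Lipschitz. Expanding in Hermite polynomials and using $1-r^d\le d(1-r)$,
\begin{equation}\label{eq:herm}
\E(\phi(Z)-\psi(Z'))^2\le\E(\phi(Z)-\psi(Z))^2+(1-r)\big(\E\phi'(Z)^2+\E\psi'(Z)^2\big).
\end{equation}
Put $d_k=1-r_k$ and $q_k=\E(\mathsf X_k-\mathsf X_k')^2$, so that $d_1=q_0=0$.

\paragraph*{The positions} Apply \eqref{eq:herm}, conditionally on the past, to $T_k(\mathsf X_{k-1},\cdot)$ and $T_k(\mathsf X'_{k-1},\cdot)$. Lemma~\ref{lem:T} gives
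\begin{equation}\label{eq:recq}
q_k\le e^{2\lambda_k}(q_{k-1}+2\delta_kd_k).
\end{equation}

\paragraph*{The increments} Let $\phi_x(z)=u(t_k,T_k(x,z))-u(t_{k-1},x)$. For every $x$, the variable $\phi_x(Z)$ is centered. By Lemma~\ref{lem:T} and the identity $\E u_x(t_k,\mathsf X_k)^2=1$,
\[
\E\big[\phi'_{\mathsf X_{k-1}}(Z_k)^2\big]\le e^{2\lambda_k}\delta_k .
\]
The absence of a constant factor in this bound is what prevents exponential growth in $p$.

The $L^2$ norm of $\phi_x(Z)-\phi_{x'}(Z)$ is the standard deviation of
\[
\int_{x'}^x\Big[u_x\big(t_k,T_k(y,Z)\big)+u_x\big(t_k,T_k(y,Z)\big)\big(\partial_yT_k(y,Z)-1\big)\Big]\dd y .
\]
By the Gaussian Poincar\'e inequality, the first term in the bracket has standard deviation at most $\|u_{xx}(t_k,\cdot)\|_\infty e^{\lambda_k}\sqrt{\delta_k}$. The second is bounded by $\|u_x(t_k,\cdot)\|_\infty\lambda_ke^{\lambda_k}$. By Lemma~\ref{lem:growth}, their sum is at most
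\[
Ce^{\lambda_k}\sqrt{\delta_k}\,\big(y_k^{-4/5}+y_k^{-6/5}\sqrt{\delta_k}\big)\le Ce^{\lambda_k}\sqrt{\delta_k}\;y_k^{-5/6}.
\]
In the last step we used $\sqrt{\delta_k}\le y_k^{-1/8}p^{-1/2}\le Cy_k^{3/8}$. So \eqref{eq:herm} gives
\[
\E(\Delta_k-\Delta_k')^2\le2\delta_ke^{2\lambda_k}\big(d_k+Cy_k^{-5/3}q_{k-1}\big).
\]
By \eqref{eq:rk}, $d_{k+1}=\eta+\rho\,\E(\Delta_k-\Delta_k')^2/(2\delta_k)$. Therefore
\begin{equation}\label{eq:recd}
d_{k+1}\le\eta+e^{2\lambda_k}\big(d_k+Cy_k^{-5/3}q_{k-1}\big).
\end{equation}

\paragraph*{Solving the recursion} Define
\[
a_k=\sqrt p\,y_k^{-17/24},\qquad\nu_k=\frac{y_k^{-23/24}}{\sqrt p},\qquad Q_k=d_{k+1}+a_kq_k .
\]
Each of $a_k\delta_k$, $y_k^{-5/3}/a_k$ and $\lambda_k$ is at most $C\nu_k$. The weights $a_k$ increase with $k$. Combining \eqref{eq:recq} and \eqref{eq:recd},
\[
Q_k\le\eta+e^{C\nu_k}\,\frac{a_k}{a_{k-1}}\,Q_{k-1},\qquad Q_0=0 .
\]
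We have $\sum_{k=1}^p\nu_k\le24\sqrt p$ and $a_p/a_0\le p+1$. Hence $q_p\le Q_p\le p(p+1)e^{C\sqrt p}\eta$. By Fact~\ref{fact:se}, bounded convergence and Lemma~\ref{lem:growth},
\[
\lim_N\Sens_\eta(m_p)^2=\E(\mathsf M_p-\mathsf M_p')^2\le Cy_p^{-4/5}q_p\le e^{C\sqrt p}\,\eta .
\]
This completes the proof of Proposition~\ref{prop:amp}. \qed

\end{document}
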